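\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{enumerate}
\usepackage{slashed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CF}{C_{\mathcal F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
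\newcommand{\Scalminus}{\Scal^{-}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\SW}{\operatorname{SW}}

\title[Kodaira dimension and Ricci bounds]{Kodaira dimension of four-manifolds with almost nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a closed symplectic four-manifold and any Riemannian metric on it with a lower bound on the Ricci curvature and an upper bound on the diameter. We show that if the mean value of the negative part of the scalar curvature is small enough, then the Kodaira dimension is at most zero. The volume is allowed to collapse. This determines which minimal K\"ahler surfaces have almost nonnegative Ricci curvature. The picture changes when the Seiberg--Witten invariants vanish: the connected sum of a $K3$ surface with any number of copies of $\Sp^2\times\Sp^2$ is almost Ricci-flat. This determines, up to homeomorphism, which simply connected four-manifolds have almost nonnegative Ricci curvature.
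\end{abstract}

\maketitle

\section{Introduction}

A sign on the Ricci curvature has strong topological consequences, and a basic problem is to decide which of them survive when the sign is allowed to fail slightly. A closed manifold has \emph{almost nonnegative Ricci curvature} if for each $\varepsilon>0$ it carries a metric with $\diam(g)^2\Ric_g\geq-\varepsilon g$. It is \emph{almost Ricci-flat} if one can arrange $\diam(g)^2|\Ric_g|\leq\varepsilon$.

Three obstructions to almost nonnegative Ricci curvature in dimension $n$ are well known. By work of S.~Gallot and M.~Gromov, the first Betti number is at most $n$, and in the spin case $|\widehat A|\leq 2^{n/2-1}$; see \cite{Gallot,Gromov,Berard}. By a theorem of V.~Kapovitch and B.~Wilking \cite{KW}, the fundamental group is virtually nilpotent. For a simply connected four-manifold these say only that, in the spin case, the signature satisfies $|\tau|\leq16$. In the other direction, J.-P.~Sha and D.~Yang \cite{ShaYang} constructed metrics of positive Ricci curvature on all of the manifolds $a\CP\#b\CPb$ and $\#r(\Sp^2\times\Sp^2)$.

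In dimension four the Seiberg--Witten equations provide a further source of obstructions. Write $\Scalminus_g=\max\{-\Scal_g,0\}$. The following inequality is due to C.~LeBrun.

\begin{theorem}[\cite{LeBrun96,LeBrun99}]
Let $M$ be a complex surface of general type, and let $K_0$ be the canonical class of its minimal model. Then every Riemannian metric $g$ on $M$ satisfies
\begin{equation}\label{eq:lebrun}
\int_M(\Scalminus_g)^2\,dV_g\geq32\pi^2K_0^2>0.
\end{equation}
\end{theorem}

\begin{corollary}
No surface of general type has almost nonnegative Ricci curvature.
\end{corollary}

\begin{proof}
Scale the metrics to have diameter one. Their volumes are bounded by Bishop's inequality, so the left side of \eqref{eq:lebrun} tends to zero.
\end{proof}

Surfaces of general type have Kodaira dimension two, while minimal K\"ahler surfaces of Kodaira dimension zero are Ricci-flat \cite{Yau}. This leaves open the question of whether a surface of Kodaira dimension one can have almost nonnegative Ricci curvature. No inequality like \eqref{eq:lebrun} can answer it, because the minimal surfaces of Kodaira dimension one collapse with bounded Ricci curvature \cite{LeBrun99}.

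Collapse is also the obstacle to compactness arguments. V.~Kapovitch and J.~Lott \cite{KL} proved that an almost Ricci-flat spin four-manifold with $\widehat A\neq0$ is a $K3$ surface, provided that $\vol/\diam^4$ stays bounded below. Without that bound, M.~Anderson's examples \cite{Anderson} show that topology can disappear in the limit, and the known structure theory \cite{Lott} needs further hypotheses. To our knowledge it was not known whether a Dolgachev surface, or an exotic $K3$ surface, can be almost Ricci-flat.

Our first theorem answers the question, for all symplectic four-manifolds and with a uniform gap.

\begin{theorem}\label{thm:kodaira}
For $R,D>0$, let $\F=\F(R,D)$ be the family of closed, connected, oriented Riemannian four-manifolds $(M,g)$ such that
\begin{enumerate}[(a)]
\item $\Ric_g\geq-Rg$;
\item $\diam(g)\leq D$.
\end{enumerate}
There is an $\varepsilon_\F>0$ with the following property. Suppose that $(M,g)\in\F$ satisfies
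\begin{equation}\label{eq:hypothesis}
\frac1{\vol_g(M)}\int_M\Scalminus_g\,dV_g\leq\varepsilon_\F .
\end{equation}
Then every symplectic form on $M$ inducing its orientation has Kodaira dimension at most zero.
\end{theorem}

The metric need not be related to the symplectic form, and no lower bound on the volume is assumed. The theorem has a counterpart for smooth four-manifolds. When $b^+\geq2$, we call a spin$^c$ structure \emph{basic} if its Seiberg--Witten invariant is nonzero.

\begin{theorem}\label{thm:basic}
Let $(M,g)\in\F$ satisfy \eqref{eq:hypothesis}. Suppose that $b^+(M)\geq2$ and that $M$ has a basic spin$^c$ structure. Then:
\begin{enumerate}[(1)]
\item $b^+(M)\leq3$;
\item any two distinct basic structures satisfy $\bigl(c_1(\s)-c_1(\s')\bigr)^2<0$;
\item if $2\chi+3\tau\geq0$, then there is exactly one basic structure, and it has $c_1=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:kaehler}
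Let $M$ be a compact K\"ahler surface, regarded as a smooth manifold.
\begin{enumerate}[(1)]
\item If $M$ is minimal, then it has almost nonnegative Ricci curvature if and only if it is rational, is ruled over an elliptic curve, or has Kodaira dimension zero.
\item If $M$ has nonnegative Kodaira dimension, then it is almost Ricci-flat if and only if it carries a Ricci-flat metric.
\end{enumerate}
\end{corollary}

In particular, no Dolgachev surface has almost nonnegative Ricci curvature, although each is homeomorphic to $\CP\#9\CPb$. By Theorem~\ref{thm:basic}(3), the same holds for every manifold obtained from $K3$ by Fintushel--Stern surgery along a knot with nontrivial Alexander polynomial, since these have nonzero basic classes \cite{FS}.

The method is adapted from the work of E.~Bryden and Z.~Xie \cite{BX} on the stability of tori and of the Positive Mass Theorem. They use the Lichnerowicz formula to show that the squared norm of a harmonic spinor is a nearly constant density. Products formed from the spinor are then almost parallel. Finally, the Bochner formula and the Ricci lower bound give control where the density may be small. Their spinors come from index theory on covers, or from Witten's equation. Ours come from the Seiberg--Witten equations perturbed by a harmonic form $t\omega$, as in the work of C.~Taubes \cite{Taubes}, except that we take $t$ small rather than large.

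Here is an outline. Suppose that two spin$^c$ structures, differing by a line bundle $E$, both admit solutions. In Section~\ref{sec:monopoles} we show that the two rescaled spinors $\phi$ and $\phi'$ are almost parallel and that both square approximately to $\omega$. Their Hermitian product is therefore an almost parallel section of $E$ of definite size. When $c_1(E)^2\geq0$, the curvature of $E$ is also small in $L^2$. In Section~\ref{sec:bundles} we show, using the Ricci lower bound, that such a bundle has a section without zeros. In Section~\ref{sec:kodaira} we apply this to a power of the canonical bundle of the minimal model.

Our second result shows that the hypothesis on Seiberg--Witten invariants cannot be dropped, and that the volume bound in the theorem of Kapovitch and Lott is necessary.

\begin{theorem}\label{thm:examples}
For every $r\geq0$, the spin manifold $K3\#r(\Sp^2\times\Sp^2)$ is almost Ricci-flat.
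\end{theorem}

\begin{corollary}\label{cor:homeo}
A closed, simply connected, smooth four-manifold is homeomorphic to one with almost nonnegative Ricci curvature if and only if it is not spin or has $|\tau|\leq16$.
\end{corollary}

Two questions are not settled here. We do not know whether a blown-up $K3$ or Enriques surface can have almost nonnegative Ricci curvature. We also do not know whether a homotopy $K3$ surface with almost nonnegative Ricci curvature must be diffeomorphic to $K3$.

Section~\ref{sec:background} collects the analytic inequalities and the gauge theory that we use. Sections~\ref{sec:bundles} and~\ref{sec:monopoles} contain the estimates. Theorems~\ref{thm:kodaira} and~\ref{thm:basic} and Corollary~\ref{cor:kaehler} are proved in Section~\ref{sec:kodaira}. Section~\ref{sec:examples}, which is independent of the rest, proves Theorem~\ref{thm:examples} and Corollary~\ref{cor:homeo}.

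\section{Background}\label{sec:background}

\begin{notation}
The symbol $\CF$ stands for a positive constant depending only on $R$ and $D$, and $C$ for a universal one. Both may differ between occurrences. All norms are taken with respect to the normalized volume measure:
\[
\|h\|_p=\Bigl(\fint_M|h|^p\Bigr)^{1/p},\qquad \fint_Mh=\frac1{\vol_g(M)}\int_Mh\,dV_g .
\]
We write $\Delta=\operatorname{div}\nabla$. A \emph{unit harmonic form} is a self-dual harmonic $2$-form $\omega$ with $\|\omega\|_2=1$.
\end{notation}

Thanks to this normalization, the following inequalities are insensitive to collapse.

\begin{proposition}\label{prop:sobolev}
Let $(M,g)\in\F$. Then $\vol_g(M)\leq\CF$, and every Lipschitz function $h$ satisfies
\begin{align}
\Bigl\|h-\fint_Mh\Bigr\|_4&\leq\CF\|dh\|_2,\label{eq:sobolev}\\
\max h-\min h&\leq\CF\|dh\|_8.\label{eq:morrey}
\end{align}
\end{proposition}

\begin{proof}
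The volume bound is Bishop's inequality. The Sobolev inequality $\|h\|_4\leq\CF\|dh\|_2+\|h\|_2$ follows from \cite[Theorem 7.1.13 and Proposition 7.1.17]{Petersen}. Together with the Li--Yau lower bound for the first eigenvalue \cite{LY}, it gives \eqref{eq:sobolev}.

For \eqref{eq:morrey}, fix a point and let $h_r$ be the mean of $h$ over the ball $B_r$ about it. For $r\leq\diam(g)$, the Poincar\'e inequality on balls \cite[Theorem 7.1.13]{Petersen} and Bishop--Gromov comparison give
\[
|h_r-h_{r/2}|\leq\CF\,r\fint_{B_r}|dh|
\leq\CF\,r\Bigl(\frac{\vol_g(M)}{\vol_g(B_r)}\Bigr)^{1/8}\|dh\|_8
\leq\CF\,r^{1/2}\|dh\|_8 .
\]
Now sum over $r=2^{-j}\diam(g)$, $j\geq0$.
\end{proof}

We turn to the Seiberg--Witten equations \cite{Witten,Morgan}. Let $\s$ be a spin$^c$ structure with positive spinor bundle $S^+$. For a unitary connection $A$ on its determinant line bundle, put $f_A=iF_A$. This is a real closed form representing $2\pi c_1(\s)$. Define the quadratic map $q\colon S^+\to\Lambda^+$ by requiring that
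\[
\langle F\cdot\Phi,\Phi\rangle=-4\langle iF,q(\Phi)\rangle
\]
for all imaginary $2$-forms $F$.

If $E$ is a Hermitian line bundle, then $\s\otimes E$ has positive spinor bundle $S^+\otimes E$ and first Chern class $c_1(\s)+2c_1(E)$. For $\Phi\in S^+$ and $\Phi'\in S^+\otimes E$, the product $\langle\Phi',\Phi\rangle$ lies in $E$. Since $q$ is a multiple of the Hopf map, we have
\begin{equation}\label{eq:hopf}
8|q(\Phi)|^2=|\Phi|^4,\qquad
8\langle q(\Phi),q(\Phi')\rangle=2|\langle\Phi',\Phi\rangle|^2-|\Phi|^2|\Phi'|^2 .
\end{equation}

Given a real self-dual form $\eta$, the equations are
\begin{equation}\label{eq:SW}
\slashed D_A\Phi=0,\qquad f_A^++q(\Phi)=\eta .
\end{equation}
We allow solutions with $\Phi=0$. For any solution, the Lichnerowicz formula reads
\begin{equation}\label{eq:lichnerowicz}
\tfrac12\Delta|\Phi|^2=|\nabla\Phi|^2+\tfrac14\Scal_g|\Phi|^2+2|q(\Phi)|^2-2\langle\eta,q(\Phi)\rangle .
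\end{equation}

For $x\in H^2(M;\R)$, let $x^+$ be the self-dual part of the harmonic form representing $2\pi x$. Then $c_1(\s)^+$ is the $L^2$ projection of $f_A^+$ onto the self-dual harmonic forms.

When $b^+=1$, we choose one of the two components of $\{x:x^2>0\}$ and call it the \emph{forward cone}. If $M$ is symplectic, we choose the component containing the symplectic class. Let $\omega_g$ be the unit harmonic form whose class lies in the forward cone, and define $a(x)$ by
\begin{equation}\label{eq:a}
x^+=a(x)\,\omega_g,\qquad\text{so that}\qquad a(x)=\frac{2\pi\,x\cdot[\omega_g]}{\vol_g(M)} .
\end{equation}

\begin{theorem}[{\cite{Witten,Morgan,KM,LiLiu,Taubes}}]\label{thm:facts}
Let $M$ be a closed, connected, oriented four-manifold, and let $\bar\s$ denote the conjugate of $\s$.
\begin{enumerate}[(a)]
\item If $b^+\geq2$, there is an integer invariant $\SW(\s)$, and $\SW(\bar\s)=\pm\SW(\s)$. If $\SW(\s)\neq0$, then $c_1(\s)^2\geq2\chi+3\tau$, and \eqref{eq:SW} has a solution for every $g$ and every $\eta$.
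\item If $b^+=1$, there are two integer invariants $\SW^\pm(\s)$, and $\SW^-(\s)=\pm\SW^+(\bar\s)$. If $\SW^+(\s)\neq0$, then for every $g$ the equations \eqref{eq:SW} with $\eta=t\omega_g$ have a solution whenever $t>a(c_1(\s))$.
\item Suppose that $b^+=1$ and $c_1(\s)^2=2\chi+3\tau$. Then
\[
|\SW^+(\s)-\SW^-(\s)|=
\begin{cases}
1&\text{if }b_1=0,\\
\frac12\bigl|\langle c_1(\s)\cup y_1\cup y_2,[M]\rangle\bigr|&\text{if }b_1=2,
\end{cases}
\]
where $y_1,y_2$ is a basis of $H^1(M;\Z)$.
\item Suppose that $M$ is symplectic with canonical class $K$. The canonical spin$^c$ structure, whose first Chern class is $-K$, has $\SW=\pm1$ if $b^+\geq2$, and $\SW^+=\pm1$ if $b^+=1$.
\end{enumerate}
Up to sign, the invariants are preserved by diffeomorphisms that preserve the orientation and, when $b^+=1$, the forward cone.
\end{theorem}

\begin{definition}[{See \cite{Li}}]\label{def:kodaira}
A closed symplectic four-manifold is a symplectic blow-up of a minimal one $(M_0,\Omega_0)$. Let $K_0$ be the canonical class of $M_0$. The \emph{Kodaira dimension} is
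\[
\kappa=
\begin{cases}
-\infty&\text{if }K_0\cdot[\Omega_0]<0\text{ or }K_0^2<0,\\
0&\text{if }K_0\cdot[\Omega_0]=0\text{ and }K_0^2=0,\\
1&\text{if }K_0\cdot[\Omega_0]>0\text{ and }K_0^2=0,\\
2&\text{if }K_0\cdot[\Omega_0]>0\text{ and }K_0^2>0.
\end{cases}
\]
For K\"ahler surfaces it agrees with the holomorphic Kodaira dimension.
\end{definition}

\section{Line bundles with small curvature}\label{sec:bundles}

A section that is almost parallel in $L^2$ may still vanish on a small set. In this section we show that, when the curvature of the bundle is small, one can replace it by a section with no zeros. Under stronger curvature hypotheses, estimates of this type for eigensections appear in \cite{ACGR,BBC}. We will have only an $L^2$ bound on the curvature, which is exactly the critical norm in dimension four.

Throughout the section, $(M,g)\in\F$ and $E\to M$ is a Hermitian line bundle with a unitary connection of curvature $-ib$.

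\begin{lemma}\label{lem:gradient}
There is a $\delta_\F\in(0,1)$ such that the following holds for $0<\delta\leq\delta_\F$. Suppose that $\|b\|_2\leq\delta$ and $\|d^*b\|_2\leq\delta$. If $u$ is a section with $\nabla^*\nabla u=\lambda u$, $\lambda\leq\delta$ and $\|u\|_2=1$, then
\[
\|\nabla u\|_8\leq\CF\sqrt\delta .
\]
\end{lemma}

\begin{proof}
Put $\alpha=\nabla u$, $w=|\alpha|$ and $X=\|w\|_8$. The $E$-valued $1$-form $\alpha$ satisfies
\[
d_\nabla\alpha=-ib\otimes u,\qquad d_\nabla^*\alpha=\lambda u .
\]
The Bochner formula for $E$-valued $1$-forms therefore gives
\[
\bigl|\nabla^*\nabla\alpha+\Ric_g(\alpha)-\lambda\alpha\bigr|\leq C|b|w+|d^*b||u| .
\]
Using $\Ric_g\geq-Rg$ and $\lambda\leq1$, we obtain
\begin{equation}\label{eq:bochner}
\tfrac12\Delta w^2\geq-(R+1+C|b|)w^2-|d^*b||u|w .
\end{equation}
Since $\min|u|\leq1$ and $|d|u||\leq w$, inequality \eqref{eq:morrey} gives $\|u\|_\infty\leq1+\CF X$.

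Multiply \eqref{eq:bochner} by $w^2$ and integrate. By the Cauchy--Schwarz inequality and $\|w\|_6\leq X$,
\[
\tfrac12\|d(w^2)\|_2^2\leq(R+1)\|w\|_4^4+C\delta X^4+\delta(1+\CF X)X^3 .
\]
On the other hand, \eqref{eq:sobolev} gives
\[
X^4=\|w^2\|_4^2\leq\CF\bigl(\|d(w^2)\|_2^2+\|w\|_4^4\bigr).
\]
If $\delta_\F$ is small, the terms containing $\delta X^4$ can be absorbed, and we are left with
\[
X^4\leq\CF\|w\|_4^4+\CF\delta X^3 .
\]
Finally, $\|w\|_4\leq\|w\|_2^{1/3}X^{2/3}$ and $\|w\|_2^2=\lambda\leq\delta$. Hence
\[
X^4\leq\CF\delta^{2/3}X^{8/3}+\CF\delta X^3,
\]
which implies $X\leq\CF\sqrt\delta$.
\end{proof}

\begin{proposition}\label{prop:trivial}
After decreasing $\delta_\F$, the following holds. Suppose that $\|b\|_2\leq\delta_\F$ and $\|d^*b\|_2\leq\delta_\F$, and that $E$ has a nonzero section $u$ with $\|\nabla u\|_2^2\leq\delta_\F\|u\|_2^2$. Then $E$ is trivial.
\end{proposition}

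\begin{proof}
The lowest eigenvalue of $\nabla^*\nabla$ is at most $\delta_\F$. Let $u_0$ be a corresponding eigensection with $\|u_0\|_2=1$, so that $\max|u_0|\geq1$. Lemma~\ref{lem:gradient} and \eqref{eq:morrey} give
\[
\min|u_0|\geq1-\CF\sqrt{\delta_\F},
\]
where $\CF$ does not change when $\delta_\F$ is decreased. So $u_0$ has no zeros once $\delta_\F$ is small.
\end{proof}

\section{Scalar curvature bounds on monopoles}\label{sec:monopoles}

We begin with the standard estimate for the unperturbed equations \cite{Witten,LeBrun96}.

\begin{lemma}\label{lem:unperturbed}
If \eqref{eq:SW} has a solution for $\s$ with $\eta=0$, then $\|c_1(\s)^+\|_2\leq\|\Scalminus_g\|_2$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:lichnerowicz} and using \eqref{eq:hopf}, we find
\[
2\|q(\Phi)\|_2^2\leq\tfrac14\fint_M\Scalminus_g|\Phi|^2\leq\|\Scalminus_g\|_2\|q(\Phi)\|_2 .
\]
The form $c_1(\s)^+$ is an orthogonal projection of $f_A^+=-q(\Phi)$, so the claim follows.
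\end{proof}

We now use a perturbation that is small, but large compared with $\Scalminus_g$. For the rest of the section we assume that $(M,g)\in\F$, that $0<t<\frac13$, and that
\begin{equation}\label{eq:standing}
\|\Scalminus_g\|_2\leq t^2 .
\end{equation}

\begin{definition}\label{def:admissible}
Let $\omega$ be a unit harmonic form. A spin$^c$ structure $\s$ is \emph{$(t,\omega)$-admissible} if $\|c_1(\s)^+\|_2\leq3t^2$ and \eqref{eq:SW} has a solution $(A,\Phi)$ with $\eta=t\omega$. In that case we put $\phi=t^{-1/2}\Phi$.
\end{definition}

In terms of $\phi$, the curvature equation and the Lichnerowicz formula become
\begin{align}
f_A^+&=t\bigl(\omega-q(\phi)\bigr),\label{eq:curvature}\\
\tfrac12\Delta|\phi|^2&=|\nabla\phi|^2+\tfrac14\Scal_g|\phi|^2+2t|q(\phi)|^2-2t\langle\omega,q(\phi)\rangle .\label{eq:scaled}
\end{align}
Our first observation is that $\phi$ is an approximate square root of $\omega$.

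\begin{lemma}\label{lem:root}
If $\s$ is $(t,\omega)$-admissible, then
\[
\|q(\phi)\|_2\leq1+\tfrac t2,\qquad\|q(\phi)-\omega\|_2^2\leq8t .
\]
\end{lemma}

\begin{proof}
Integrating \eqref{eq:scaled} and using \eqref{eq:standing} gives
\[
2t\|q(\phi)\|_2^2\leq(t^2+2t)\|q(\phi)\|_2,
\]
which is the first estimate. Next, pair \eqref{eq:curvature} with the harmonic form $\omega$:
\[
\fint_M\langle q(\phi),\omega\rangle=1-\frac1t\fint_M\langle c_1(\s)^+,\omega\rangle\geq1-3t .
\]
Thus $\|q(\phi)-\omega\|_2^2\leq(1+\frac t2)^2-2(1-3t)+1\leq8t$.
\end{proof}

The next lemma shows that the density of the spinors is nearly constant, and that their weighted energy is small. Compare \cite[Section 4]{BX}.

\begin{lemma}\label{lem:density}
There is a $t_\F>0$ such that the following holds for $t\leq t_\F$. Let $\s$ and $\s'$ be $(t,\omega)$-admissible, with spinors $\phi$ and $\phi'$, and put $\rho=|\phi|^2+|\phi'|^2$. Then
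\[
\|d\rho\|_2^2+\fint_M\rho\bigl(|\nabla\phi|^2+|\nabla\phi'|^2\bigr)\leq\CF\,t .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:root} and \eqref{eq:hopf}, we have $\|\rho\|_2\leq C$. Put $P=\frac14\Scalminus_g+t|\omega|$, so that $\|P\|_2\leq2t$. Since $2|q(\phi)|\leq|\phi|^2$, adding the two copies of \eqref{eq:scaled} gives
\[
\tfrac12\Delta\rho\geq|\nabla\phi|^2+|\nabla\phi'|^2-P\rho .
\]
Multiply by $\rho$, integrate, and apply \eqref{eq:sobolev}:
\[
\tfrac12\|d\rho\|_2^2+\fint_M\rho\bigl(|\nabla\phi|^2+|\nabla\phi'|^2\bigr)
\leq2t\|\rho\|_4^2\leq\CF\,t\bigl(\|d\rho\|_2^2+\|\rho\|_2^2\bigr).
\]
For small $t$ the gradient term on the right is absorbed.
\end{proof}

\begin{corollary}\label{cor:length}
If $t\leq t_\F$ and some spin$^c$ structure is $(t,\omega)$-admissible, then
\[
\bigl\||\omega|^2-1\bigr\|_1\leq\CF\sqrt t .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:density} with $\phi'=\phi$, so that $\rho=2\sqrt8\,|q(\phi)|$. By \eqref{eq:sobolev}, the function $|q(\phi)|$ is within $\CF\sqrt t$ of a nonnegative constant in $L^2$. By Lemma~\ref{lem:root}, so is $|\omega|$. Since $\|\omega\|_2=1$, the constant is within $\CF\sqrt t$ of $1$. Hence $\||\omega|-1\|_2\leq\CF\sqrt t$, and the Cauchy--Schwarz inequality gives the claim.
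\end{proof}

\subsection{The product of two monopoles}

Two spinors that are square roots of the same form differ only by a phase. This phase is the section to which we apply Section~\ref{sec:bundles}.

\begin{proposition}\label{prop:key}
After decreasing $t_\F$, the following holds for $t\leq t_\F$. If $\s$ and $\s\otimes E$ are both $(t,\omega)$-admissible and $c_1(E)^2\geq0$, then $E$ is trivial.
\end{proposition}

\begin{proof}
Let $(A,\phi)$ and $(A',\phi')$ be the two rescaled solutions. There is a unitary connection on $E$ for which the connection on $S^+\otimes E$ is the tensor product connection. Its curvature is $-ib$, where $b=\frac12(f_{A'}-f_A)$. We check the three hypotheses of Proposition~\ref{prop:trivial}.

The perturbation cancels when we subtract the two copies of \eqref{eq:curvature}, leaving
\begin{equation}\label{eq:bplus}
b^+=\tfrac t2\bigl(q(\phi)-q(\phi')\bigr).
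\end{equation}
So $\|b^+\|_2\leq Ct$ by Lemma~\ref{lem:root}. Moreover,
\[
\int_M\bigl(|b^+|^2-|b^-|^2\bigr)\,dV_g=\int_Mb\wedge b=4\pi^2c_1(E)^2\geq0 .
\]
Therefore $\|b\|_2\leq Ct$.

Since $b$ is closed, $d^*b=2d^*b^+$. Differentiating \eqref{eq:bplus} gives
\[
|d^*b|\leq Ct\bigl(|\phi||\nabla\phi|+|\phi'||\nabla\phi'|\bigr),
\]
and so $\|d^*b\|_2\leq\CF\,t$ by Lemma~\ref{lem:density}.

Finally, consider the section $u=\langle\phi',\phi\rangle$ of $E$. We have
\[
|\nabla u|^2\leq\bigl(|\phi||\nabla\phi'|+|\phi'||\nabla\phi|\bigr)^2\leq\rho\bigl(|\nabla\phi|^2+|\nabla\phi'|^2\bigr),
\]
so $\|\nabla u\|_2^2\leq\CF\,t$, again by Lemma~\ref{lem:density}. By \eqref{eq:hopf} and Lemma~\ref{lem:root},
\[
\|u\|_2^2\geq4\fint_M\langle q(\phi),q(\phi')\rangle\geq4\bigl(1-C\sqrt t\bigr)\geq1
\]
for small $t$. Thus Proposition~\ref{prop:trivial} applies once $t_\F$ is small enough.
\end{proof}

\section{Kodaira dimension}\label{sec:kodaira}

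Fix $t\leq t_\F$ with $0<t<\frac13$. It will be decreased twice below, by amounts depending only on $\F$. Set
\[
\varepsilon_\F=\frac{t^4}{4R}.
\]
Every member of $\F$ has $\Scalminus_g\leq4R$, so \eqref{eq:hypothesis} implies \eqref{eq:standing}.

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
By Theorem~\ref{thm:facts}(a) and Lemma~\ref{lem:unperturbed}, each basic structure is $(t,\omega)$-admissible for every unit harmonic form $\omega$.

Suppose that $b^+\geq4$, and choose $L^2$-orthonormal unit harmonic forms $\omega_1,\dots,\omega_4$. Apply Corollary~\ref{cor:length} to the forms $\omega_i$ and to $(\omega_i+\omega_j)/\sqrt2$ for $i\neq j$. This gives
\[
\sum_{i,j}\bigl\|\langle\omega_i,\omega_j\rangle-\delta_{ij}\bigr\|_1\leq\CF\sqrt t .
\]
For small $t$, the Gram matrix of the four forms is then invertible at some point. This is impossible because $\Lambda^+$ has rank three, and (1) follows.

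Two distinct basic structures differ by a nontrivial line bundle $E$. Proposition~\ref{prop:key} gives $c_1(E)^2<0$, which is (2).

If $2\chi+3\tau\geq0$, every basic structure has $c_1(\s)^2\geq0$. Its conjugate is basic and has first Chern class $-c_1(\s)$, so (2) forces $\bar\s=\s$. Since $\s$ is the tensor product of $\bar\s$ with the determinant line bundle of $\s$, we get $c_1(\s)=0$. A second application of (2) shows that $\s$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kodaira}]
Suppose that $\kappa\geq1$. Then $M=M_0\#k\CPb$, where
\begin{equation}\label{eq:positive}
K_0^2\geq0,\qquad K_0\cdot[\Omega_0]>0 .
\end{equation}
We regard $H^2(M_0)$ as a summand of $H^2(M)$, identify line bundles with their Chern classes, and write $e_1,\dots,e_k$ for the exceptional classes. By \eqref{eq:positive}, no nonzero power of $K_0$ is trivial.

Let $\s_0$ be the canonical spin$^c$ structure of $M_0$, and put $\s_m=\s_0\otimes K_0^m$. Then
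\[
c_1(\s_m)=(2m-1)K_0,\qquad\bar\s_m=\s_{1-m}.
\]
Let $\ft$ range over the spin$^c$ structures on $k\CPb$ with first Chern class $\sum_j\pm e_j$. The canonical structure of $M$ is $\s_0\#\ft$ for one such $\ft$.

Complex conjugation on the $j$th summand gives an orientation-preserving diffeomorphism of $M$ which reverses $e_j$ and is the identity away from that summand. When $b^+=1$ it preserves the forward cone, because that cone contains $[\Omega_0]$. Hence the absolute values of the invariants of $\s_m\#\ft$ do not depend on $\ft$.

\medskip
\noindent\emph{Case 1: $b^+\geq2$.}
By Theorem~\ref{thm:facts}(a) and (d), both $\s_0\#\ft$ and $\s_1\#\ft$ are basic. They are distinct, and their Chern classes differ by $2K_0$, which has nonnegative square. This contradicts Theorem~\ref{thm:basic}(2).

\medskip
\noindent\emph{Case 2: $b^+=1$.}
Write $N_m^\pm=|\SW^\pm(\s_m\#\ft)|$. Theorem~\ref{thm:facts}(b) and (d) give
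\begin{equation}\label{eq:symmetry}
N_0^+=1,\qquad N_m^-=N_{1-m}^+ .
\end{equation}
We first show that all the relevant self-dual parts are small. By \eqref{eq:positive}, the class $K_0$ is a nonzero element of the closed forward cone, so $a(K_0)>0$. Choose $\ft$ so that
\[
a\bigl(c_1(\s_0\#\ft)\bigr)=-a(K_0)-\sum_j|a(e_j)| .
\]
This number is negative, so by Theorem~\ref{thm:facts}(b) the unperturbed equations for $\s_0\#\ft$ have a solution. Lemma~\ref{lem:unperturbed} now yields
\begin{equation}\label{eq:small}
a(K_0)+\sum_j|a(e_j)|\leq t^2 .
\end{equation}
In particular,
\[
4\pi^2K_0^2\leq\int_M|K_0^+|^2\,dV_g\leq t^4\vol_g(M)\leq\CF\,t^4 .
\]
Since $K_0^2$ is a nonnegative integer, it vanishes if $t$ is small.

Next we find a second structure with nonzero invariant. We have
\[
0=K_0^2=2\chi(M_0)+3\tau(M_0)=9-4b_1-b^-(M_0).
\]
Also $1-b_1+b^+$ is even, because $M$ is almost complex. So $b_1$ is $0$ or $2$. For every $m$ we have $c_1(\s_m\#\ft)^2=-k=2\chi(M)+3\tau(M)$. By Theorem~\ref{thm:facts}(c), the wall-crossing number of $\s_m\#\ft$ is $1$ if $b_1=0$, and is
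\[
\tfrac12|2m-1|\,\bigl|\langle K_0\cup y_1\cup y_2,[M]\rangle\bigr|
\]
if $b_1=2$. It therefore vanishes either for all $m$ or for none.

If it always vanishes, then $N_1^+=N_0^-=N_0^+=1$ by \eqref{eq:symmetry}. If it never vanishes, then one of $N_2^+$ and $N_2^-=N_{-1}^+$ is nonzero. In both situations there is an $m\in\{-1,1,2\}$ with $N_m^+\neq0$.

By \eqref{eq:small}, the structures $\s_0\#\ft$ and $\s_m\#\ft$ both satisfy $|a(c_1)|\leq3t^2<t$. By Theorem~\ref{thm:facts}(b), both are $(t,\omega_g)$-admissible. They differ by the bundle $K_0^m$, which has square zero. Proposition~\ref{prop:key} shows that this bundle is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kaehler}]
If $M$ has almost nonnegative Ricci curvature, we may scale the metrics to have diameter one. They eventually lie in $\F(1,1)$ and satisfy \eqref{eq:hypothesis}, so $\kappa\leq0$.

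For (1), a minimal surface with $\kappa=-\infty$ is $\CP$ or is ruled over a curve. If the curve has genus at least two, then $M$ has a double cover with $b_1\geq6$. Almost nonnegative Ricci curvature passes to finite covers, so this contradicts the Gallot--Gromov bound $b_1\leq4$.

Conversely, minimal rational surfaces have metrics of positive Ricci curvature, and minimal surfaces with $\kappa=0$ are Ricci-flat \cite{Yau}. A minimal ruled surface over an elliptic curve is one of the two $\Sp^2$-bundles over $\T^2$. These are the flat bundles whose holonomy in $SO(3)$ is trivial or is the Klein four-group, so both are isometric quotients of $\Sp^2\times\R^2$.

For (2), suppose that $M$ is almost Ricci-flat. Then $\kappa=0$, and $2\chi+3\tau=-k$, where $k$ is the number of blow-ups. The Gauss--Bonnet and signature formulas give
\[
4\pi^2(2\chi+3\tau)=\int_M\Bigl(2|W^+|^2+\tfrac1{24}\Scal_g^2-\tfrac12|\Ric_g^\circ|^2\Bigr)dV_g,
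\]
where $\Ric^\circ_g$ is the trace-free Ricci tensor. The integral of the last term tends to zero along the sequence of metrics. So $k=0$, and $M$ is Ricci-flat by \cite{Yau}. The converse is immediate.
\end{proof}

\section{Almost Ricci-flat stabilizations of the $K3$ surface}\label{sec:examples}

The construction follows the principle of Anderson \cite{Anderson}, who inserted Riemannian Schwarzschild metrics along the short circles of a collapsing torus. We insert pairs of Taub--NUT metrics instead, which keeps the manifold spin. Taub--NUT metrics also appear in L.~Foscolo's collapsing Ricci-flat $K3$ surfaces \cite{Foscolo}, all with the same orientation. Here the two members of each pair have opposite orientations.

The suspension of the Hopf action is a circle action on $\Sp^4$ with two fixed points and orbit space $\Sp^3$. Let $N$ be the complement of an invariant tubular neighborhood of a free orbit. Every circle in $\Sp^4$ is unknotted, so $N$ is diffeomorphic to $D^2\times\Sp^2$. Write $\Sp^1_\ell$ for the circle of length $2\pi\ell$.

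\begin{lemma}\label{lem:block}
Let $B\subset\R^3$ be a closed ball. For $0<\ell\leq1$ there are invariant metrics $g_\ell$ on $N$ which agree near the boundary with the flat metric on $B\times\Sp^1_\ell$, have bounded diameter, and satisfy $|\Ric_{g_\ell}|\leq C(B)\ell$.
\end{lemma}

\begin{proof}
Identify the orbit space of $N$ with $B$, in such a way that the orbit map is the Hopf map near each fixed point. Let $p_1,p_2\in B$ be the images of the fixed points. Over $B\setminus\{p_1,p_2\}$ we have a principal circle bundle, which is trivial over $\partial B$.

Choose a smooth function $v\geq0$ on $B\setminus\{p_1,p_2\}$ that vanishes near $\partial B$ and equals $1/(2|x-p_j|)$ near $p_j$. Choose a connection form $\theta$ that is the product connection near $\partial B$ and the standard Hopf connection near $p_j$. Thus $d\theta=\pm *dv$ near $p_j$, with opposite signs at the two points. Both choices are independent of $\ell$. Set
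\[
g_\ell=(1+\ell v)\,dx^2+\ell^2(1+\ell v)^{-1}\theta^2 .
\]
Over fixed neighborhoods of $p_1$ and $p_2$ this is the Taub--NUT metric. It extends smoothly across the fixed point and is Ricci-flat for either sign.

Over the remaining compact set, write locally $\theta=d\varphi+\beta$ and put $y=\ell\varphi$. Then
\[
g_\ell=(1+\ell v)\,dx^2+(1+\ell v)^{-1}(dy+\ell\beta)^2,
\]
which differs from the Euclidean metric by $O(\ell)$ in $C^2$. So the full curvature tensor is $O(\ell)$ there. The diameter is bounded because $v^{1/2}$ is integrable along rays to $p_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Start from the flat orbifold $(\T^3\times\Sp^1_\ell)/\pm1$, where $\T^3$ is fixed. Resolve its sixteen singular points with Eguchi--Hanson metrics of scale $\ell^2$, cut off on annuli of radius comparable to $\ell$. The Eguchi--Hanson metric of scale $s$ differs from the flat cone by $O(s^4|x|^{-4})$, with the corresponding bounds on derivatives. The Ricci curvature of the glued metric is therefore $O(\ell^8\ell^{-6})=O(\ell^2)$. The underlying manifold is the Kummer $K3$ surface.

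For small $\ell$, the flat part contains $r$ disjoint copies of $B\times\Sp^1_\ell$, where $B$ is a ball independent of $\ell$. Replace each of them by $(N,g_\ell)$, gluing equivariantly. We obtain a manifold $M_r$ carrying metrics of bounded diameter with $|\Ric|=O(\ell)$. It remains to identify $M_r$.

We claim that $M_r$ is spin. Of the two spin structures on $\Sp^2\times\Sp^1$, exactly one admits a lift of the circle action. The spin structure of the Kummer surface is induced by its holomorphic volume form, which is translation invariant on the flat part. So the circle action on $B\times\Sp^1_\ell$ lifts to it. The action on $N$ also lifts to the spin structure of $N$, since the weights $(1,\pm1)$ at a fixed point define a contractible loop in $SO(4)$. Hence the two spin structures agree along each gluing region, which proves the claim.

Each replacement is a surgery on a circle in a simply connected four-manifold. Such a surgery is a connected sum with one of the two $\Sp^2$-bundles over $\Sp^2$ \cite[Section 5.2]{GS}. The nontrivial bundle is not spin, so $M_r$ is diffeomorphic to $K3\#r(\Sp^2\times\Sp^2)$.
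\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homeo}]
The signature and the spin condition depend only on the oriented homeomorphism type. Since $\widehat A=-\tau/8$, necessity follows from the Gallot--Gromov bound $|\widehat A|\leq2$.

For sufficiency we use the theorems of Freedman, Donaldson and Rokhlin; see \cite[Section 1.2]{GS}. If $M$ is not spin, it is homeomorphic to some $a\CP\#b\CPb$. If it is spin with $\tau=0$, it is homeomorphic to some $\#r(\Sp^2\times\Sp^2)$, where $r=0$ means $\Sp^4$. These manifolds have positive Ricci curvature \cite{ShaYang}.

Otherwise $M$ is spin with $|\tau|=16$, and we orient it so that $\tau=-16$. Then $b^+\geq3$ by Donaldson's theorem \cite{Donaldson}. So $M$ is homeomorphic to $K3\#r(\Sp^2\times\Sp^2)$ with $r=b^+-3$, and Theorem~\ref{thm:examples} applies.
\end{proof}

\end{document}
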